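\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\eps}{\varepsilon}
\newcommand{\snabla}{\slashed\nabla}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\dist}{dist}

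\begin{document}

\title{Triviality of the Weakly Coupled Critical Higgs--Yukawa$_4$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the critical Higgs--Yukawa model in four dimensions, with small bare couplings, becomes a free field theory when its ultraviolet cut-off is removed, uniformly in the volume. The renormalised Yukawa coupling obeys Landau's formula, the ratio of the two couplings converges to the Pendleton--Ross value, and both wave function renormalisations diverge like explicit powers of the logarithm of the cut-off. For imaginary Yukawa coupling, the same analysis produces a non-Gaussian, asymptotically free continuum limit on the four-dimensional torus. The proof is a self-contained, non-perturbative renormalisation group argument.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

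In the 1950s, Landau and his school summed the leading logarithms of perturbation theory for electrodynamics and for the Yukawa interaction \cite{AGK54,LP55}. They found that a bare coupling $g$ at the cut-off scale $\Lambda$ is observed at unit distances as a coupling $g_\Lambda$ with
\begin{equation}\label{e:Landau}
g_\Lambda^{-2}\approx g^{-2}+\mathrm{const}\cdot\log\Lambda\;.
\end{equation}
Since the constant is positive, the interaction should disappear as $\Lambda\to\infty$. The Yukawa interaction is the one through which the Higgs field gives the fermions their masses, and this predicted \emph{triviality} is a standard reason for regarding the Higgs sector of the Standard Model as an effective theory.

The derivation of \eqref{e:Landau} discards almost all terms of a series which is not expected to converge. To our knowledge it has never been justified for a four-dimensional Yukawa model, however small the fixed bare coupling. Beyond perturbation theory the question has been studied numerically, see \cite{CJKL19} and the references there. In this article we prove \eqref{e:Landau}, and triviality, for the weakly coupled critical model.

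\subsection{Constructive Results for Bosons and Fermions}

The rigorous theory of Yukawa models concerns dimensions in which they are super-renormalisable. Two dimensions were treated in the 1970s \cite{GJ71,Sch72,Sei75}, and ultraviolet stability in three dimensions was studied in \cite{MS80}. Our starting point is the work of Chandra, Hairer and Peev \cite{CHP25}. Following the Grassmann stochastic analysis of \cite{ABDG22}, they solved a regularised Langevin dynamic for the Higgs--Yukawa$_2$ model locally in time, and they removed the regularisation in \cite{CHP25b}. These methods rest on subcriticality, which fails in four dimensions.

For marginal interactions, the known results concern bosons or fermions separately. The closest ones are the proofs of infrared freedom for weakly coupled critical $\phi^4_4$ by Gaw\k{e}dzki and Kupiainen \cite{GK85} and by Feldman, Magnen, Rivasseau and S\'en\'eor \cite{FMRS87}. Bauerschmidt, Brydges and Slade treated multicomponent fields \cite{BBS14}, as well as a supersymmetric version in which a boson and a scalar fermion share one covariance and one coupling \cite{BBS15}. Aizenman and Duminil-Copin \cite{ADC21} proved triviality of one-component $\phi^4_4$ at all couplings, using random currents, which are not available in the presence of Dirac fermions. Purely fermionic marginal models, such as the two-dimensional Gross--Neveu model \cite{GK85c,Duc24}, have no large field problem.

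The Higgs--Yukawa$_4$ model has the large field problem of $\phi^4_4$ and two further difficulties. Its wave function renormalisations diverge, so they cannot be absorbed once and for all at the initial scale. Moreover, the leading term of its beta function involves graphs with four vertices, whereas the non-perturbative analyses of $\phi^4_4$ only need to identify the second order.

\subsection{Overview of Main Results}

\subsubsection{The Higgs--Yukawa$_4$ Model}

Fix $k\in\{1,2,4\}$ and identify $\R^k$ with the real numbers, the complex numbers or the quaternions. We view these as complex matrices of size $n_0=1,1,2$, with the first basis vector being the identity. Fix also $n\ge1$. The fermions $\psi,\bar\psi$ take values in $\CC^4\otimes\CC^{n_0}\otimes\CC^n$ and its dual, so each has $N=4n_0n$ components. Let $\gamma_1,\dots,\gamma_4$ be Hermitian Dirac matrices, $\gamma_5=\gamma_1\gamma_2\gamma_3\gamma_4$ and $P_\pm=\frac12(1\pm\gamma_5)$. For $\phi\in\R^k$ set $Y(\phi)=P_+\otimes\phi+P_-\otimes\phi^*$. The action is
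\begin{equation}\label{e:action}
\int\Big(\frac12|\nabla\phi|^2+\bar\psi\snabla\psi\Big)+V\;,\qquad
V=\int\Big(\frac{m^2}2|\phi|^2+g\,\bar\psi Y(\phi)\psi+\frac\lambda4|\phi|^4\Big)\;.
\end{equation}
For $k=1$ this is the four-dimensional version of the model of \cite{CHP25}, with massless fermions. For $k=4$ it is the $SU(2)\times SU(2)$ model of a Higgs doublet coupled to $n$ degenerate fermion doublets.

We work on the torus of side $M$, with $\phi$ periodic and $\psi,\bar\psi$ antiperiodic. Put
\[
\chi(p)=(1+|p|^2)^{-8}\;,\qquad S(p)=(i\slashed p)^{-1}\;.
\]
Let $\E$ integrate the mean of $\phi$ against Lebesgue measure, its other modes against the Gaussian measure with covariance $\chi(p/\Lambda)|p|^{-2}$, and the fermions against the Gaussian state with covariance $\chi(p/\Lambda)S(p)$. The cut-off model is $\langle F\rangle=\E[Fe^{-V}]/\E[e^{-V}]$. Integrating out the fermions would produce the Fredholm determinant of $1+g\chi(\cdot/\Lambda)SY(\phi)$.

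Define
\[
\beta=\tfrac12(N+8-2k)\;,\qquad \Pi(r)=(k+8)r^2+(N-\beta)r-N\;,
\]
and let $r_-<0<r_+$ be the roots of $\Pi$. We call a family of momenta \emph{non-exceptional} if it sums to zero but no proper non-empty subfamily does.

\begin{theorem}\label{t:main}
For every $\varrho\ge1$ there are an integer $L\ge2$ and $g_*,\Lambda_*>0$ with the following property. Let $0<g\le g_*$ and $\varrho^{-1}\le\lambda/g^2\le\varrho$. Then there is $\mu_c(g,\lambda)\in\R$ such that the model with $m^2=\mu_c\Lambda^2$ has $\E[e^{-V}]\ne0$ for all powers $\Lambda\ge\Lambda_*$ and $M\ge1$ of $L$. Moreover, there are positive numbers $g_\Lambda,\lambda_\Lambda,Z_B,Z_F$, depending on $(g,\lambda,\Lambda)$ but not on $M$, for which the following holds. Write $\phi_R=Z_B^{1/2}\phi$, $\psi_R=Z_F^{1/2}\psi$, $\bar\psi_R=Z_F^{1/2}\bar\psi$ and $\eta=g_\Lambda^{1/2}+\Lambda^{-2}$.
\begin{enumerate}
\item \emph{(Landau's formula.)} One has
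\[
\frac1{g_\Lambda^2}=\Big(\frac1{g^2}+\frac\beta{8\pi^2}\log\Lambda\Big)\big(1+O(g_\Lambda^{1/2})\big)\;.
\]
\item \emph{(Universality.)} For fixed $(g,\lambda)$ and $\Lambda\to\infty$, one has $\lambda_\Lambda/g_\Lambda^2\to r_+$. Both $Z_B(\log\Lambda)^{-N/(2\beta)}$ and $Z_F(\log\Lambda)^{-k/(2\beta)}$ converge to positive limits.
\item \emph{(Triviality.)} Smear finitely many components of $\phi_R,\psi_R,\bar\psi_R$ with test functions on $\R^4$ whose Fourier transforms lie in $C_c^\infty(\R^4\setminus\{0\})$. The expectation of their product differs by $O(\eta)$ from its value for independent free fields on the same torus with covariances $|p|^{-2}$ and $S(p)$.
\item \emph{(Sharpness.)} For $M=1$ and non-exceptional momenta, the Fourier modes of the fields satisfy
\begin{align*}
\big\langle\phi_R^1(p_1)\psi_R(p_2)\bar\psi_R(p_3)\big\rangle&=-g_\Lambda\big(|p_1|^{-2}S(p_2)S(-p_3)+O(\eta)\big)\;,\\
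\big\langle\phi_R^1(p_1)\cdots\phi_R^1(p_4)\big\rangle&=-6\lambda_\Lambda\big(|p_1|^{-2}\cdots|p_4|^{-2}+O(\eta)\big)\;.
\end{align*}
\end{enumerate}
The implicit constants may depend on the test functions and momenta, but not on $g,\lambda,\Lambda,M$.
\end{theorem}

\begin{proof}
The first two statements follow from Proposition~\ref{p:flow}. The proof is completed in Section~\ref{s:proofs}.
\end{proof}

By this uniformity, the critical theory converges to the free theory on $\R^4$ as $\Lambda,M\to\infty$ at any relative speed. This remains true if the bare couplings depend on $\Lambda$ in an arbitrary way within the stated region.

\subsubsection{Imaginary Coupling}

If $g^2<0$, then \eqref{e:Landau} predicts asymptotic freedom instead. Reversing a sign in order to escape triviality is an old idea, pursued for $\phi^4_4$ at negative coupling in \cite{GK85b}. Imaginary couplings have been considered in the physics literature, see for example \cite{BGP23,CS23}. In the present model the quartic coupling stays positive along the asymptotically free trajectory.

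\begin{theorem}\label{t:AF}
Let $M=1$. There is a sequence of cut-offs $\Lambda\to\infty$ together with imaginary couplings $g$, real $m^2$ and positive $Z_B,Z_F$, with
\[
g^2\sim-\frac{8\pi^2}{\beta\log\Lambda}\;,\qquad\lambda=r_-g^2>0\;,
\]
along which all correlation functions of $\phi_R,\psi_R,\bar\psi_R$ converge as distributions. In the limit, neither $\langle\phi\psi\bar\psi\rangle$ nor the connected four-point function of $\phi$ vanishes. If $k=1$ and $n$ is even, then the laws of $\phi_R$ are probability measures, and they converge to a non-Gaussian probability measure on distributions over $\R^4/\Z^4$.
\end{theorem}

\begin{proof}
See Section~\ref{s:proofs}.
\end{proof}

\begin{remark}
Like \cite{GK85,FMRS87}, Theorem~\ref{t:main} is a statement about weak coupling and a critical mass. We do not treat large bare couplings or the massive phases, and we use one particular regularisation. In Theorem~\ref{t:AF} we do not claim uniqueness of the limit, and the limit is not expected to be reflection positive.
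\end{remark}

\subsubsection{The Method}

We put $\eps=\lambda^{1/4}$ and use the fields $\Phi=\eps\phi$ and $\Psi=\eps^{1/2}\psi$. The interaction is then of order one and the fluctuations are small. Our main technical result, Theorem~\ref{t:step}, is that one renormalisation step is a \emph{smooth} map on a fixed Banach space, up to and including $\eps=0$. At $\eps=0$ nothing is integrated, so that contractivity reduces to Taylor's theorem. The covariance is one of the variables of the map, which lets us renormalise the fields at every step while keeping fluctuations of finite range.

Smoothness removes the need for perturbation theory inside the step. It shows that the flow of the couplings has a Taylor expansion in $\eps$ with remainders uniform in the scale. Its coefficients can therefore be identified at a fixed cut-off, from ordinary one-loop graphs.

Several ingredients are taken from earlier work. The polymer representation goes back to Brydges and Yau \cite{BY90}, and we use it with finite range fluctuations as in \cite{BMS03}. The cancellation on small sets is a variant of the one in \cite{Bry09}. The seminorms, the field scale $\lambda^{-1/4}$ and the polymer weights follow Brydges and Slade \cite{BS15}. Moving the kinetic term into the covariance at each step is standard for fermions \cite{BG90}. As in \cite{OS73,ABDG22,CHP25}, we use that smooth Gaussian fermions are bounded operators. Our identification of the flow is in the spirit of the step scaling function of \cite{LWW91}. The one-loop coefficients are well known, see \cite{FGKT16}, and the attractive ratio of couplings is the phenomenon found by Pendleton and Ross \cite{PR81}.

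\subsection{Notations and Conventions}

We first fix a bound $\bar y$ on $|g|/\sqrt\lambda$. We then choose, in this order, a large integer $L$, large numbers $A$ and $R$ with $R$ a power of $L$, a small $\delta$, and a small bound on $\eps$. Constants $C,c>0$ are independent of $L,A,R,\delta$ unless a subscript says otherwise. The symbols $O$ and $\lesssim$ may depend on these parameters, but not on the volume or on the number $j$ of steps. We write $O_j$ when dependence on $j$ is allowed.

Let $\T_l=\R^4/L^l\Z^4$ for $l\ge1$, with distances measured in the supremum norm. A \emph{block} is a closed unit cube with integer corners. A \emph{polymer} $X$ is a union of blocks, $|X|$ is their number, and differences of polymers are taken blockwise. Distinct connected components of a polymer are at distance at least $1$. A connected polymer is \emph{small} if $1\le|X|\le16$. Every small polymer containing a block $b$ lies in the concentric cube $b^*$ of side $31$. At most $C^s$ connected polymers of size $s$ contain a given block.

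For $X\subset\T_{l+1}$, let $\overline X$ be the smallest polymer of $\T_l$ with $X\subset L\overline X$. Then $|\overline{b^*}|\le16$, and for connected $X$
\begin{equation}\label{e:geom}
|\overline X|\le16+32|X|/L\;.
\end{equation}
Indeed, $X$ is covered by a walk through at most $2|X|$ blocks, and any $L$ consecutive blocks of the walk contribute at most $16$ blocks to $\overline X$.

\section{Functionals and Polymer Activities}

\subsection{Norms}\label{s:norms}

We write $\bPhi=(\Phi,\Psi,\bar\Psi)$ and describe a \emph{functional} $F(\bPhi)$ by its Taylor coefficients $F_{a,c}(\Phi)$, $a,c\ge0$, at the points $(\Phi,0,0)$ with $\Phi$ a real $C^3$ field. Thus $F_{a,c}(\Phi)$ is a continuous linear form on test functions with $a$ bosonic and $c$ fermionic arguments, having continuous mixed derivatives of order up to three in each argument. It is symmetric in the former arguments and antisymmetric in the latter, it depends continuously on $\Phi$, and its derivative in $\Phi$ is $(a+1)F_{a+1,c}$. Functionals are multiplied like Taylor series. For $t>0$ set
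\[
|F|_{X,\Phi,t}=\sum_{a,c}t^{a+c}\sup_h|F_{a,c}(\Phi)(h)|\;.
\]
Here the supremum is over test functions $h$ whose components, together with all these mixed derivatives, are bounded by $1$ on $X^{a+c}$. This seminorm is submultiplicative, since $h$ can be paired with one factor after the other, and it decreases as $X$ grows. If it is finite for all $\Phi$, then $F$ depends only on the fields in $X$.

Let $\|\Phi\|_X$ be the $C^3$ norm on $X$, and let $\rho_b(\Phi)$ be the supremum of the third derivatives on $b$. We define
\[
w_t(X,\Phi)=\exp\Big(\frac1t\sum_{b\subset X}\rho_b(\Phi)^2-t\int_X|\Phi|^2\Big)\;,\qquad
\|F\|_{X,t}=\sup_\Phi\frac{|F|_{X,\Phi,t}}{w_t(X,\Phi)}\;.
\]
Comparing $\Phi$ with a quadratic Taylor polynomial gives $\|\Phi\|_b^2\le C(\rho_b(\Phi)^2+\int_b|\Phi|^2)$. Hence, for $t>t'$,
\begin{equation}\label{e:slack}
w_t(X,\Phi)\le w_{t'}(X,\Phi)\exp\Big(-c_{t,t'}\sum_{b\subset X}\|\Phi\|_b^2\Big)\;.
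\end{equation}

For a local polynomial $W$ we write $W(X)$ for its integral over $X$. Set
\[
\cV=\operatorname{span}\{|\Phi|^4,\ |\Phi|^2,\ \bar\Psi Y(\Phi)\Psi\}\;,\quad
\cQ=\operatorname{span}\{1,\ |\nabla\Phi|^2,\ \Phi\cdot\Delta\Phi,\ \bar\Psi\snabla\Psi,\ \partial_\mu\bar\Psi\gamma_\mu\Psi\}\;.
\]
Suppose that $V\in\cV$ has bounded complex coefficients and that its quartic coefficient has real part at least $\frac18$. From $|e^{-V}|\le\exp(-\operatorname{Re}V_{0,0}+|V-V_{0,0}|)$ we obtain, for every closed set $X$,
\begin{equation}\label{e:stab}
|e^{-V(X)}|_{X,\Phi,16}\le\exp\int_X\Big(-\frac{|\Phi|^4}8+C(1+|\Phi|^3)\Big)\le\exp\int_X\big(C-16|\Phi|^2\big)\;.
\end{equation}

\subsection{Gaussian Integration and Dilations}

For functionals of two multiplets $(\bPhi,\bxi)$ we use the same definitions, with the weight $w_t(X,\Phi)\exp(\sum_{b\subset X}\|\xi\|_b^2)$, where $\xi$ is the bosonic part of $\bxi$. Let $\Gamma=(\Gamma_B,\Gamma_F)$ be a pair of real radial Fourier multipliers with $\Gamma_B\ge0$. We write $\E_\Gamma$ for the Gaussian expectation in $\bxi$ with covariances $\Gamma_B(p)$ and $-i\slashed p\,\Gamma_F(p)$, and we put $\|\Gamma\|=\sup_p(1+|p|^2)^9|\Gamma(p)|$.

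\begin{lemma}\label{l:gauss}
The following statements hold uniformly in the polymer $X$ and the torus.
\begin{enumerate}
\item If $\|\Gamma\|\le c$, then $\|\E_\Gamma F\|_{X,2}\le2^{|X|}\|F\|_{X,4}$. On this convex set of covariances, the operator $2^{-|X|}\E_\Gamma$ between these norms has bounded derivatives of all orders in $\Gamma$.
\item For real $\theta=(\theta_B,\theta_F)$ near $(1,1)$, let $\theta\bPhi=(\theta_B\Phi,\theta_F\Psi,\theta_F\bar\Psi)$. The operator $F\mapsto F\circ\theta$ from $\|\cdot\|_{X,2}$ to $\|\cdot\|_{X,1}$ is bounded and has bounded derivatives of all orders in $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Sobolev's inequality, $\sum_{b\subset X}\|\xi\|_b^2\le C\|\xi\|_{H^6(X)}^2$. The right-hand side is a quadratic form in independent standard Gaussians, with operator norm at most $C\|\Gamma\|$ and trace at most $C\|\Gamma\||X|$. Its exponential therefore has expectation at most $2^{|X|}$.

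The fermionic components of $\bxi$, and their derivatives up to order three, can be realised as sums of a creation and an annihilation operator of norm at most $C\|\Gamma\|^{1/2}$, see \cite{OS73} and \cite[Section~2]{CHP25}. (Equivalently, one can use Gram's inequality for determinants.) Their $c$-point function is thus a test function of norm at most $(C\|\Gamma\|)^{c/2}\le1$. This proves the first bound. By the Gaussian interpolation formula, a derivative in $\Gamma$ pairs two $\bxi$-arguments of $F$ with the kernel of the variation $\dot\Gamma$, which is a test function of norm at most $C\|\dot\Gamma\|$. The combinatorial factors are polynomial in $a+c$ and are absorbed by lowering $t$.

Similarly, a derivative in $\theta$ multiplies $F_{a,c}$ by $a$ or $c$, or inserts $\Phi$ into $(a+1)F_{a+1,c}$. This costs a decrease of $t$ and a factor $1+\|\Phi\|_X$, which \eqref{e:slack} absorbs. Finally, $w_2(X,\theta_B\Phi)\le w_{3/2}(X,\Phi)$ for $\theta_B$ near $1$.
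\end{proof}

\subsection{Symmetries and Power Counting}

The kinetic terms, the elements of $\cV$ and all our Gaussian integrals are invariant under the following transformations.
\begin{enumerate}
\item Integer translations, and rotations by $\pi/2$ in coordinate planes, lifted to spinors.
\item The reflection of $x_\mu$, with $\Psi\mapsto\gamma_\mu\gamma_5\Psi$, $\bar\Psi\mapsto\bar\Psi\gamma_5\gamma_\mu$ and $\Phi\mapsto\Phi^*$.
\item The group $U(n)$, and the chiral transformations $\Phi\mapsto u\Phi v^*$, $\Psi\mapsto(vP_++uP_-)\Psi$, $\bar\Psi\mapsto\bar\Psi(u^*P_++v^*P_-)$, where $u,v\in\R^k$ are unit vectors.
\end{enumerate}
There is also a reality condition. Choose a matrix $\mathsf C$ with $\overline{\gamma_\mu}=\mathsf C\gamma_\mu\mathsf C^{-1}$, where the bar denotes entrywise conjugation. Conjugate the coefficients of a functional and then substitute $\Psi\mapsto\mathsf C\Psi$, $\bar\Psi\mapsto\bar\Psi\mathsf C^{-1}$, $\Phi\mapsto\pm\overline\Phi$. This antilinear map multiplies the Yukawa monomial by $\pm1$ and fixes the other seven monomials. We take the upper sign for Theorem~\ref{t:main} and the lower sign for Theorem~\ref{t:AF}, and call the fixed functionals \emph{real}.

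We say that $F_{a,c}$ has dimension $a+\frac32c$. For even functionals this is an integer. Let $\mathsf TF$ be the part of the Taylor series of $F$ at $0$ of dimension at most $4$.

\begin{lemma}\label{l:loc}
Let $P=\mathsf TP$ depend only on the fields in $b^*$, and suppose that it is invariant under those symmetries generated by 1--3 which preserve $b$. There is a unique $\Loc P\in\cV\oplus\cQ$ such that each coefficient $(P-(\Loc P)(b))_{a,c}(0)$ annihilates the polynomial test functions of total degree at most $4-a-\frac32c$. The coefficients of $\Loc P$ are bounded by $C|P|_{b^*,0,1}$, and $\Loc P$ is real if $P$ is.
\end{lemma}

\begin{proof}
On these test functions, $P$ agrees with a unique polynomial of dimension at most $4$ in the fields and their derivatives at the centre of $b$, where each derivative has dimension one. This polynomial is invariant, and we claim that it lies in $\cV\oplus\cQ$.

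Consider first the purely bosonic terms. The chiral group is transitive on spheres, so these terms are even, and those without derivatives are polynomials in $|\Phi|^2$. Rotations exclude a single derivative and force two derivatives to be contracted with each other. The chiral group and the reflections then force the two fields to be contracted as well.

By $U(n)$ invariance, the remaining terms are bilinear in $(\bar\Psi,\Psi)$ and act trivially on $\CC^n$. Rotations by $\pi$ conjugate spinor matrices by $\gamma_\mu\gamma_\nu$, and the commutant of these matrices is spanned by $P_\pm$. This leaves $\bar\Psi P_\pm a_\pm\Psi$, $\bar\Psi P_\pm a_\pm(\Phi)\Psi$ with $a_\pm(\Phi)$ linear, and $\bar\Psi\gamma_\mu P_\pm a_{\mu,\pm}\partial_\mu\Psi$, where the coefficients are $n_0\times n_0$ matrices. The first type is odd under $(u,v)=(1,-1)$. By chiral invariance and Schur's lemma, $a_+(\Phi)$ is a multiple of $\Phi$, $a_-(\Phi)$ is a multiple of $\Phi^*$, and $a_{\mu,\pm}$ is scalar. Reflections and rotations by $\pi/2$ make the coefficients independent of $\pm$ and $\mu$. This proves the claim.

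Applied to $W(b)$ with $W\in\cV\oplus\cQ$, the same procedure returns $W$ plus terms with more derivatives. It is therefore an invertible map of $\cV\oplus\cQ$, and the lemma follows.
\end{proof}

Define the rescaling $\sigma\bPhi=(L^{-1}\Phi,L^{-3/2}\Psi,L^{-3/2}\bar\Psi)(\cdot/L)$ and write $F^\sigma=F\circ\sigma$.

\begin{lemma}\label{l:irr}
Let $X$ be small, let $U=\overline X$, and let $F$ be even with $\mathsf TF=0$. Then
\[
|F^\sigma|_{U,\Phi,1}\le CL^{-5}(1+\|\Phi\|_U)^5\exp\big(16L^{-8}\|\Phi\|_U^2\big)\|F\|_{X,1}\;.
\]
If one only assumes $F_{0,0}(0)=0$, the same holds with $L^{-1}$ in place of $L^{-5}$. For $P$ as in Lemma~\ref{l:loc} and $U=\overline{b^*}$,
\[
\big|\big(P-(\Loc P)(b)\big)^\sigma\big|_{U,\Phi,1}\le CL^{-5}(1+\|\Phi\|_U)^4|P|_{b^*,0,1}\;.
\]
\end{lemma}

\begin{proof}
Rescaling multiplies the norm of a test function by at most $L^{-a-3c/2}$, which suffices for the coefficients of dimension at least $5$. For the others put $d=5-a-\frac32c$. Taylor's formula expresses $F_{a,c}(\sigma\Phi)$ as an integral over $s\in[0,1]$ of bounded multiples of $F_{a+d,c}(s\sigma\Phi)$, with $d$ arguments equal to $\sigma\Phi$. Since $\|\sigma\Phi\|_X\le\|\Phi\|_U/L$ and $w_1(X,s\sigma\Phi)\le\exp(16L^{-8}\|\Phi\|_U^2)$, the first bound follows. For its variant, use the same formula only for $a=c=0$, with $d=1$.

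In the last bound, the coefficients at $0$ that can be non-zero have $d\in\{1,2,3\}$. Let $h$ be a test function of norm one on $U$, and subtract from $h(\cdot/L)$ its Taylor polynomial of total degree $d-1$ at the centre of $b$. By Lemma~\ref{l:loc} this does not change the pairing. The remainder and all its mixed derivatives are bounded by $CL^{-d}$ on $(b^*)^{a+c}$. This proves the bound at $\Phi=0$, and it extends to all $\Phi$ because the functional is a polynomial of degree at most four.
\end{proof}

\subsection{The Space of Effective Theories}\label{s:states}

An \emph{activity} assigns a functional $K(X)$ to each non-empty connected polymer. We extend it to all polymers by taking the product over components, with $K(\emptyset)=1$, and set
\[
\|K\|=\sup_{X\text{ connected}}A^{(|X|-16)_+}\|K(X)\|_{X,1}\;.
\]
It is convenient to treat all volumes at once.

\begin{definition}
The real Banach space $\mathcal K$ consists of families of real activities invariant under the symmetries 1--3. A family has one member for each torus $\T_l$, $l\ge1$, and for each choice of periodic or antiperiodic fermions. Any two members must agree, after lifting to $\R^4$, on polymers which fit into a cube of half the side of the smaller torus. The norm is the supremum of $\|K\|$ over the family.
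\end{definition}

Let $\mathcal F$ be the space of real radial $C^{17}$ functions on $\R^4$ with the norm
\[
\|f\|=\max_{d\le17}\sup_q\,(1+|q|^2)^9|\nabla^df(q)|\;,
\]
and put $u_f(q)=\chi(q)+|q|^2f(q)$. If $\|f\|\le\frac12$, then $\frac12\chi\le u_f\le\frac32\chi$.

\begin{definition}
An \emph{effective theory} is a tuple $x=(\eps,y,\nu,K,f)$, where $\eps,\nu\in\R$, $K\in\mathcal K$ and $f=(f_B,f_F)\in\mathcal F^2$. The number $y$ is real for Theorem~\ref{t:main} and imaginary for Theorem~\ref{t:AF}. On each torus $\T$ we set
\[
V=\tfrac14|\Phi|^4+\tfrac\nu2|\Phi|^2+y\bar\Psi Y(\Phi)\Psi\;,\qquad\cZ_x=\sum_{X\subset\T}e^{-V(\T\setminus X)}K(X)\;.
\]
For $\eps>0$ and antiperiodic fermions, $\E_x$ is defined like $\E$, but with covariances $\eps^2u_{f_B}(p/R)|p|^{-2}$ and $\eps\,u_{f_F}(p/R)S(p)$. The \emph{physical fields} of $x$ are $\phi=\Phi/\eps$, $\psi=\Psi/\sqrt\eps$ and $\bar\psi=\bar\Psi/\sqrt\eps$.
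\end{definition}

For $K=0$ and $f=0$ we recover the model \eqref{e:action} with cut-off $R$ and
\begin{equation}\label{e:bare}
\lambda=\eps^4\;,\qquad g=\eps^2y\;,\qquad m^2=\eps^2\nu\;.
\end{equation}

If $\Phi$ has mean $\Phi_0$, then $w_1(\T,\Phi)\le\exp(C\|\nabla^3\Phi\|_{H^3}^2-|\Phi_0|^2)$. The proof of Lemma~\ref{l:gauss} therefore shows that $\E_x$ is continuous for $\|\cdot\|_{\T,1}$ on every torus, once $\eps$ is below a threshold independent of the volume. On $\T_1$ and $\T_2$ one moreover has
\begin{equation}\label{e:last}
\E_x[F]=\int_{\R^k}F_{0,0}(\Phi_0)\,d\Phi_0+O\big(\eps\|F\|_{\T,1}\big)\;.
\end{equation}
Indeed, the fermionic $c$-point functions are $O(\eps)^{c/2}$ and vanish for odd $c$, while $\Phi-\Phi_0$ is of order $\eps$, so that the mean value theorem applies. The same formula holds when a fixed finite number of derivatives in smooth directions is applied to $F$ on both sides, with the same error term.

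\section{The Renormalisation Step}

\subsection{Definition of the Step}\label{s:step}

The next lemma, proved in Appendix~\ref{a:cov}, splits a piece of finite range off any covariance in our class.

\begin{lemma}\label{l:cov}
For $L$ large and then $R$ large, there are $\delta_L\in(0,\frac12)$ and continuous affine maps $f\mapsto f'\in\mathcal F$ and $f\mapsto\Gamma_f\in\mathcal F$ such that
\begin{equation}\label{e:split}
u_f\big(p/(LR)\big)=u_{f'}(p/R)+|p|^2\Gamma_f(p)\;.
\end{equation}
The kernel of $\Gamma_f$ is supported in $\{|x|<1\}$, and $\Gamma_f\ge0$ if $\|f\|\le\delta_L$. The linear part of $f\mapsto f'$ has norm at most $\frac14$, and the image of $0$ has norm at most $\delta_L/4$.
\end{lemma}

We now define the step from $\T_{l+1}$ to $\T_l$. For small $X$ and a block $b$, put
\[
P(X)=\mathsf T\big(e^{V(X)}K(X)\big)\;,\qquad P_b=\sum_{X\supset b\text{ small}}\frac{P(X)}{|X|}\;,\qquad W=\Loc P_b=W_\cV+W_\cQ\;.
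\]
The polynomial $W$ depends neither on $b$ nor on the torus, and its coefficients are bounded by $C\|K\|$. For a functional $F$ on $\T_{l+1}$ write $F^\#(\bPhi,\bxi)=F(\sigma(\bPhi+\delta\bxi))$. We introduce three types of \emph{objects}:
\begin{center}
\begin{tabular}{llll}
\toprule
Label & Occupies & Support & Value\\
\midrule
a connected polymer $X$ & $X$ & $X$ & $K(X)^\#$\\
a block $b$ & $b$ & $b^*$ & $(e^{-V(b)})^\#-\big(e^{-V(b)+W(b)}-e^{-V(b)}P_b\big)^\sigma$\\
a pair $b\subset X$, $X$ small & $b$ & $X$ & $-|X|^{-1}\big(e^{-V(b)}P(X)\big)^\sigma$\\
\bottomrule
\end{tabular}
\end{center}
For an object $o$, let $X_o$ be the set it occupies, and let $\bar o$ be the image of its support under $X\mapsto\overline X$. A family of objects is \emph{admissible} if no block is occupied twice and its objects of the first type do not touch each other. For $U\subset\T_l$ define
\begin{equation}\label{e:F}
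F(U)=\big(e^{-W_\cQ(LU)}\big)^\sigma\sum_{\substack{\mathcal O\text{ admissible}\\ \bigcup_{o\in\mathcal O}\bar o=U}}\ \prod_{o\in\mathcal O}\mathrm{value}(o)\prod_{b\subset LU\text{ unoccupied}}\big(e^{-V(b)+W(b)}\big)^\sigma\;.
\end{equation}
This functional depends only on the fields in $U$. It factorises over the components of $U$, because each $\bar o$ is connected and objects in different components do not constrain each other.

The values of the objects of the last two types occupying $b$ add up to $(e^{-V(b)})^\#-(e^{-V(b)+W(b)})^\sigma$. Inserting this identity for every block outside $X$ in the definition of $\cZ_x$ gives
\[
\cZ_x^\#=\big(e^{W_\cQ(\T_{l+1})}\big)^\sigma\sum_{U\subset\T_l}e^{-V'(\T_l\setminus U)}F(U)\;,\qquad V'(U)=\big((V-W_\cV)(LU)\big)^\sigma\;.
\]
Here $V'=\frac{\lambda'}4|\Phi|^4+\frac{\nu'}2|\Phi|^2+y'\bar\Psi Y(\Phi)\Psi$, with $(\lambda',\nu',y')=(1,L^2\nu,y)+O(\|K\|)$. After an integration by parts,
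\[
W_\cQ(\T_{l+1})^\sigma=\mathrm{const}-\int_{\T_l}\Big(\frac{\tilde z_B}2|\nabla\Phi|^2+\tilde z_F\bar\Psi\snabla\Psi\Big)\;,
\]
where $\tilde z_B,\tilde z_F$ are real and $O(\|K\|)$. We set $z_B=\eps^2\tilde z_B$ and $z_F=\eps\tilde z_F$. Three operations remain.

First, we integrate $\bxi$ with $\Gamma=\delta^{-2}(\eps^2\Gamma_{f_B},\eps\Gamma_{f_F})$. Since $\Gamma$ has range less than $1$ and the functionals are even, $\E_\Gamma F(U)$ still factorises. By \eqref{e:split}, the remaining field has cut-off functions $u_{f'}$. The mean of $\xi$ is absorbed by the translation invariance of Lebesgue measure.

Second, we move the two kinetic terms into the Gaussian integral. These are trace class perturbations. For either species the effect is to replace $u_{f'}$ by $u_{f'}/(1+zu_{f'})=u_{f_+}/(1+z)$, where
\begin{equation}\label{e:fplus}
f_+=f'+\frac{z\,u_{f'}}{1+zu_{f'}}\Big(\frac{1-\chi}{|q|^2}-f'\Big)\;.
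\end{equation}
This is a smooth $\mathcal F$-valued function of $(z,f')$.

Third, we dilate the fields to restore our normalisations. Put $\theta_B=(\lambda')^{-1/4}$, $\theta_F^2=\theta_B\sqrt{1+z_B}/(1+z_F)$ and
\[
\eps_+=\frac\eps{\theta_B\sqrt{1+z_B}}\;,\qquad y_+=\theta_B\theta_F^2y'\;,\qquad\nu_+=\theta_B^2\nu'\;,\qquad K_+=(\E_\Gamma F)\circ\theta\;.
\]
This defines $x_+$. All operations respect the symmetries, the reality condition and the consistency between tori. By construction, $\E_x[\cZ_x]$ on $\T_{l+1}$ is a non-zero multiple of $\E_{x_+}[\cZ_{x_+}]$ on $\T_l$. In terms of physical fields, the last operation multiplies the boson by $\sqrt{1+z_B}$ and the fermions by $\sqrt{1+z_F}$.

\subsection{Smoothness and Contraction}

\begin{theorem}\label{t:step}
For suitable $L,A,R,\delta$, the map $x\mapsto x_+$ is defined whenever $|y|<2\bar y$, $\|f\|<\delta_L$ and $|\eps|,|\nu|,\|K\|$ are small enough. It has bounded derivatives of every order, as do $\eps_+/\eps$, $\tilde z_B$ and $\tilde z_F$. It sends $(0,y,\nu,0,f)$ to $(0,y,L^2\nu,0,f')$, and $\eps_+/\eps=1$ at these points. At $(0,y,0,0,f)$, the derivative of $K_+$ in $K$ is an operator $\cL_y$ which is independent of $f$ and satisfies $\|\cL_y\|\le\frac14$.
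\end{theorem}

\begin{proof}
\emph{Step 1: a uniform bound.} We drop the reality condition and allow complex $|y|\le3\bar y$, $|\nu|\le L^{-2}$ and $\|K\|\le\delta$. We claim that
\begin{equation}\label{e:Fbound}
\|F(U)\|_{U,4}\le(2A)^{-|U|}\;.
\end{equation}
Write $|\cdot|$ for the seminorm on $U$ at $(\Phi,\xi)$ with $t=8$. For blocks $B\subset U$ and $b\subset LB$, put
\[
v_b=\exp\Big(L^{-4}\big(\tfrac18\rho_B(\Phi)^2+\tfrac12\|\xi\|_B^2\big)-8\int_{b/L}|\Phi|^2\Big)\;.
\]
The product of $v_b$ over $b\subset LU$ equals $w_8(U,\Phi)\exp(\frac12\sum_B\|\xi\|_B^2)$. For $\Phi'=\Phi+\delta\xi$ we have
\[
\rho_b(\sigma\Phi')\le L^{-4}\rho_B(\Phi')\;,\qquad\int_b|\sigma\Phi'|^2=L^2\int_{b/L}|\Phi'|^2\;,\qquad|\Phi'|^2\ge\tfrac12|\Phi|^2-\delta^2|\xi|^2\;.
\]
Hence $w_1(b,\sigma\Phi')\le v_b$ when $\delta\le1/(2L)$. Since also $8(1+\delta)/L\le1$, it follows that
\begin{equation}\label{e:Kobj}
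|K(X)^\#|\le\|K\|A^{16-|X|}\prod_{b\subset X}v_b\;.
\end{equation}

For $s\in[0,1]$, the bound \eqref{e:stab} on $b/L$ shows that both $e^{-V(b)}(\sigma(\bPhi+s\delta\bxi))$ and $(e^{-V(b)+sW_\cV(b)})^\sigma$ have seminorm at most $e^{CL^{-4}}v_b$. Also $|(e^{\pm sW_\cQ(b)})^\sigma|\le\exp(C\delta(1+\|\Phi\|_B^2))$. Differentiating in $s$, we find that an object $o$ of the second or third type occupying $b$ satisfies
\[
|\mathrm{value}(o)|\le C_L\delta\,\big(1+\|\Phi\|_{\bar o}+\|\xi\|_{\bar o}\big)^4\,v_b\exp\big(C\delta\|\Phi\|_B^2\big)\;.
\]
For any $\tau>0$, the polynomial factor is at most $C_\tau\exp(\tau\sum_{B\subset\bar o}(\|\Phi\|_B^2+\|\xi\|_B^2))$. In an admissible family, a given $B$ lies in $\bar o$ for at most $CL^4$ such objects. We take $\tau$ and $\delta$ to be at most $cL^{-4}$ and apply \eqref{e:slack}. The term of \eqref{e:F} indexed by $\mathcal O$ then has $\|\cdot\|_{U,4}$ norm at most
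\[
C^{|U|}\prod_{o\in\mathcal O}C_L\delta A^{16-|X_o|}\;.
\]
By \eqref{e:geom}, $|U|\le\sum_o(16+32|X_o|/L)$. Therefore
\[
(2eA)^{|U|}\|F(U)\|_{U,4}\le\prod_{o:\,X_o\subset LU}(1+\omega_o)\;,\qquad\omega_o=C_L\delta A^{16-|X_o|}(2eCA)^{16+32|X_o|/L}\;.
\]
For $L\ge64$ and $A$ large, the sum of $\omega_o$ over the objects occupying a given block is at most $C_{L,A}\delta$. Choosing $\delta$ so that this is at most $L^{-4}$ bounds the product by $e^{|U|}$, which proves \eqref{e:Fbound}.

\emph{Step 2: smoothness.} Every Taylor coefficient of $F(U)$, evaluated on a test function, is holomorphic in $(y,\nu,K)$. By \eqref{e:Fbound}, $F$ is thus a bounded holomorphic function with values in the Banach space with norm $\sup_U(2A)^{|U|}\|F(U)\|_{U,4}$. Cauchy's estimates bound its derivatives on a smaller domain. The covariance $\Gamma$ is smooth in $(\eps,f)$, and Lemma~\ref{l:gauss} applies to it for small $\eps$ of either sign. The two parts of that lemma now give the smoothness of $K_+$. The other components are explicit.

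At $\eps=0$, the operator $\E_\Gamma$ is evaluation at $\bxi=0$. If moreover $K=0$, then every object has value zero and $\theta=(1,1)$. This gives the stated values of the map.

\emph{Step 3: contraction.} It follows that only families with a single object contribute to the derivative in $K$. Summing the objects of the third type over $b\subset X$, we get
\begin{align}
(\cL_yK)(U)={}&\sum_{X\text{ small},\ \overline X=U}\Big(e^{-V(LU\setminus X)}\big(K(X)-e^{-V(X)}P(X)\big)\Big)^\sigma\notag\\
&+\sum_{\overline{b^*}=U}\Big(e^{-V(LU)}\big(P_b-W(b)\big)\Big)^\sigma+\sum_{|X|\ge17,\ \overline X=U}\Big(e^{-V(LU\setminus X)}K(X)\Big)^\sigma\;,\label{e:lin}
\end{align}
where $X$ is always connected.

The first two sums are empty unless $|U|\le16$, and they contain at most $CL^4$ terms. By \eqref{e:stab}, the exponential prefactor in each term is bounded by $C\exp(CL^{-4}\|\Phi\|_U^2)w_{16}(U,\Phi)$. Since $\mathsf T(K(X)-e^{-V(X)}P(X))=0$, Lemma~\ref{l:irr} applies to the other factor in both sums. For large $L$, \eqref{e:slack} then bounds the $\|\cdot\|_{U,1}$ norm of each term by $CL^{-5}\|K\|$. These two sums thus contribute at most $C/L\le\frac18$ to $\|\cL_y\|$.

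By \eqref{e:Kobj} and \eqref{e:stab}, a term of the last sum has norm at most $C^{|X|}A^{16-|X|}\|K\|$. For $|X|\ge17$ and $L\ge1088$, \eqref{e:geom} gives $(|U|-16)_++16-|X|\le-|X|/34$. Each $X$ contains one of the $L^4$ blocks of $LB$, where $B$ is any fixed block of $U$. The last sum therefore contributes at most $L^4\sum_{s\ge17}C^sA^{-s/34}$, which is less than $\frac18$ for large $A$.
\end{proof}

\section{The Flow of the Couplings}

\subsection{An Approximate Critical Surface}

Let $f_j^0$ be the orbit of $0$ under $f\mapsto f'$, so that $\|f^0_j\|\le\delta_L/3$. At step $j$ we write $x=(\eps,y,\mathbf w)$ with $\mathbf w=(\nu,K,f-f_j^0)$. By Theorem~\ref{t:step}, the points $(0,y,0)$ are fixed, and the derivative of $\mathbf w_+$ in $\mathbf w$ at such a point is an operator $\mathsf M_y$ independent of $j$. It contracts the \emph{stable} components $(K,f)$ by a factor $\frac14$, independently of $\nu$. Its $\nu$-component is $L^2\nu$ plus a bounded linear function of $K$.

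\begin{lemma}\label{l:manifold}
There are functions $H_j(\eps,y)$, $j\ge0$, with $H_j(0,y)=0$ and with each derivative bounded uniformly in $j$, such that the stable components of $H_0$ vanish and
\[
\mathbf w=H_j(\eps,y)\quad\Longrightarrow\quad\mathbf w_+=H_{j+1}(\eps_+,y_+)+O(\eps^6)\;.
\]
\end{lemma}

\begin{proof}
We start from $H_j=0$ and improve the error one order at a time. Suppose that it equals $\eps^dD_j(y)+O(\eps^{d+1})$ with $d\ge1$. By Theorem~\ref{t:step}, the derivatives of $D_j$ are bounded uniformly in $j$. Since $\eps_+=\eps(1+O(\eps))$ and $y_+=y+O(\eps)$, adding $\eps^dh_j(y)$ to $H_j$ changes the error by $\eps^d(\mathsf M_yh_j-h_{j+1})+O(\eps^{d+1})$.

It remains to solve $h_{j+1}=\mathsf M_yh_j+D_j$. We solve for the stable components forwards from zero at $j=0$, and then for the $\nu$-component backwards from $j=\infty$. Both are given by geometrically convergent sums, and so are their derivatives in $y$.
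\end{proof}

Write $\mathbf w-H_j(\eps,y)=(e^\nu,e^s)$, where $e^s$ collects the stable components. We call $x$ \emph{$j$-good} if $\eps>0$ is small, $|y|\le\bar y$, $|e^\nu|\le\eps^5$ and $\|e^s\|\le\eps^{11/2}$. In that case $\mathbf w=O(\eps)$, and Lemma~\ref{l:manifold} gives
\begin{equation}\label{e:err}
\|e_+^s\|\le\tfrac14\|e^s\|+O(\eps^6)\le\eps_+^{11/2}\;,\qquad e_+^\nu=L^2e^\nu+O(\eps^{11/2})\;.
\end{equation}

\subsection{Identifying the Beta Function}

Set $\kappa=\log L/(8\pi^2)$.

\begin{proposition}\label{p:beta}
There are real functions of $(\eps,y)$,
\[
\alpha_j=\eps^4\big(y^2+O(\eps)\big)\;,\qquad\lambda_j=\eps^4\big(1+O(\eps)\big)\;,\qquad c_j^B,\ c_j^F=O(\eps^4)\;,
\]
with the following property. Let $x$ be $j$-good, and evaluate the functions with index $j$ at $x$ and those with index $j+1$ at $x_+$. Then
\begin{equation}\label{e:beta}
\begin{aligned}
\alpha_{j+1}&=\alpha_j-\kappa\beta\alpha_j^2+O(\eps^9)\;,\\
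\lambda_{j+1}&=\lambda_j-\kappa\big((k+8)\lambda_j^2+N\lambda_j\alpha_j-N\alpha_j^2\big)+O(\eps^9)\;,\\
\log(1+z_B)&=\tfrac N2\kappa\alpha_j+c_{j+1}^B-c_j^B+O(\eps^5)\;,\\
\log(1+z_F)&=\tfrac k2\kappa\alpha_j+c_{j+1}^F-c_j^F+O(\eps^5)\;.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Start from the bare theory $x_0=(\eps,y,H_0(\eps,y))$, with couplings given by \eqref{e:bare}. We fix $j$ and let $\eps\downarrow0$. The iterates $x_1,\dots,x_j$ are then smooth in $(\eps,y)$, and $\mathbf w_j=H_j(\eps_j,y_j)+O_j(\eps^6)$. The map $(\eps,y)\mapsto(\eps_j,y_j)=(\eps+O_j(\eps^2),y+O_j(\eps))$ is a local diffeomorphism which fixes the line $\eps=0$. Let $Z_B$ and $Z_F$ be the products of $1+z_B$ and of $1+z_F$ over the first $j$ steps.

\emph{Step 1: observables.} Consider $\mathcal U_j=-\log\cZ_{x_j}$ on $\T_1$ with periodic fermions, as a Taylor series in the physical fields of $x_j$. Let $\hat\lambda/4$ and $\hat g$ be its coefficients of $|\phi|^4$ and $\bar\psi Y(\phi)\psi$ on constant fields, per unit volume. Let $\Sigma_B(p)$ and $\Sigma_F(p)$ be its two-point kernels, which we evaluate at $p=0$ and at one fixed momentum $p\ne0$. Each of $\hat\lambda/\eps_j^4$, $\hat g/\eps_j^2$, $\Sigma_B/\eps_j^2$ and $\Sigma_F/\eps_j$ is a smooth function of $x_j$ which does not depend on $j$. At $\mathbf w=0$ they equal $1$, $y_j$, $0$ and $0$.

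We write $\mathsf b_j$ for any function of $y$ each of whose derivatives is bounded uniformly in $j$. Since $H_j$ is smooth uniformly in $j$, we have the following principle: if a two-point kernel is $O_j(\eps^4)$, then it equals $\eps^4\mathsf b_j+O_j(\eps^5)$. Indeed, the leading Taylor coefficient is the same in the variables $(\eps,y)$ as in $(\eps_j,y_j)$.

\emph{Step 2: perturbation theory at fixed $j$.} By the proof of Lemma~\ref{l:gauss}, Taylor series in $\eps$ are obtained by performing the operations of Section~\ref{s:step} on formal series, with $\E_\Gamma$ given by Wick's rule. In physical fields, these operations involve $\eps$ only through $(g,\lambda,m^2)$. The series for each $z$ has no constant term, and it is even in $g$ because of the symmetry $(g,\phi)\mapsto(-g,-\phi)$. Hence $z=O_j(|g|^2+\lambda+|m^2|)$.

A priori $m^2=\mu(y)\eps^3+O(\eps^4)$, so that $\Sigma_B(0)=L^{2j}\mu(y)\eps^3+O_j(\eps^4)$. By Step~1 the coefficient of $\eps^3$ is bounded uniformly in $j$, which forces $\mu=0$. Thus $m^2$, all the $z$'s and the two-point kernels are $O_j(\eps^4)$.

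Were it not for the $z$'s, $\mathcal U_j$ would be the sum of the connected Feynman graphs with propagators $v(p)|p|^{-2}$ and $v(p)S(p)$, where
\begin{equation}\label{e:v}
v(p)=\chi\big(p/(RL^j)\big)-u_{f_j^0}(p/R)\;.
\end{equation}
The $z$'s have three effects. They subtract kinetic terms from $\mathcal U_j$, they rescale the fields, and they change later propagators by $O_j(\eps^4)$. The last effect is of higher order than the terms computed below, as is the insertion of a subtracted kinetic term into a loop.

The one-particle irreducible one-loop graphs are evaluated in Appendix~\ref{a:loops}. The only other graphs contributing to $\hat g$ and $\hat\lambda$ at relative order $\eps^4$ have a self-energy on an external leg of momentum zero. For a fermionic leg they vanish, because $vS$ vanishes at $p=0$. For a bosonic leg they multiply the vertex by a bounded multiple of $\Sigma_B(0)$. Writing $\ell=j\kappa$, we obtain
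\begin{align*}
\Sigma_B(p)-\Sigma_B(0)&=|p|^2\big(\tfrac N2g^2\ell-\log Z_B\big)+\eps^4\mathsf b_j+O_j(\eps^5)\;,\\
\Sigma_F(p)&=i\slashed p\big(\tfrac k2g^2\ell-\log Z_F\big)+\eps^4\mathsf b_j+O_j(\eps^5)\;,\\
\hat g&=g-(2-k)g^3\ell-g\big(\tfrac12\log Z_B+\log Z_F\big)+\eps^6\mathsf b_j+O_j(\eps^7)\;,\\
\hat\lambda&=\lambda-(k+8)\lambda^2\ell+Ng^4\ell-2\lambda\log Z_B+\eps^8\mathsf b_j+O_j(\eps^9)\;.
\end{align*}
The principle of Step~1, applied to the first two lines, determines $\log Z_B$ and $\log Z_F$. Substituting the result into the last two lines gives
\begin{equation}\label{e:fixedj}
\begin{aligned}
\log Z_B&=\tfrac N2g^2\ell+\eps^4\mathsf b_j^1+O_j(\eps^5)\;,\\
\log Z_F&=\tfrac k2g^2\ell+\eps^4\mathsf b_j^2+O_j(\eps^5)\;,\\
\hat g^2&=g^2-\beta g^4\ell+\eps^8\mathsf b_j^3+O_j(\eps^9)\;,\\
\hat\lambda&=\lambda-\big((k+8)\lambda^2+N\lambda g^2-Ng^4\big)\ell+\eps^8\mathsf b_j^4+O_j(\eps^9)\;.
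\end{aligned}
\end{equation}
All four left-hand sides are real by the reality condition.

\emph{Step 3: uniformity in $j$.} Now regard $\hat g$ and $\hat\lambda$ as functions on the surface $\mathbf w=H_j(\eps,y)$, and define
\[
\alpha_j=\hat g^2-\eps^8\mathsf b_j^3(y)\;,\quad\lambda_j=\hat\lambda-\eps^8\mathsf b_j^4(y)\;,\quad c_j^B=\eps^4\mathsf b_j^1(y)\;,\quad c_j^F=\eps^4\mathsf b_j^2(y)\;.
\]
For $x=(\eps,y,H_j(\eps,y))$, each remainder in \eqref{e:beta} is a function of $(\eps,y)$ whose derivatives are bounded uniformly in $j$. Subtract \eqref{e:fixedj} for $j$ from \eqref{e:fixedj} for $j+1$, and use the local diffeomorphism above. This shows that, for each fixed $j$, the remainders vanish to the stated orders at $\eps=0$. By Taylor's theorem, the bounds therefore hold uniformly in $j$.

Finally, changing $\mathbf w$ by $O(\eps^5)$ changes $\eps_+/\eps$, $y_+$, $z_B$ and $z_F$ by $O(\eps^5)$. This preserves \eqref{e:beta}, which thus holds for all $j$-good $x$.
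\end{proof}

\subsection{Critical Trajectories}

Given bare couplings, we determine $\eps_0,y_0$ by \eqref{e:bare} and set $K_0=0$ and $f_0=0$. A trajectory $(x_j)$ is \emph{good} if each $x_j$ is $j$-good. For either species we write $Z_j=\prod_{i<j}(1+z_i)$.

\begin{proposition}\label{p:flow}
For a suitable $\bar y$, the following holds.
\begin{enumerate}
\item For $(g,\lambda)$ as in Theorem~\ref{t:main}, there is a $\nu_0$ whose trajectory is good for all $j$. It satisfies
\[
\alpha_j^{-1}=(g^{-2}+\beta\kappa j)\big(1+O(\eps_j)\big)\;,\qquad\lambda_j/\alpha_j\to r_+\;.
\]
The ratio $\lambda_j/\alpha_j$ stays in a fixed compact subset of $(0,\infty)$, and $Z_{B,j}\alpha_j^{N/(2\beta)}$ and $Z_{F,j}\alpha_j^{k/(2\beta)}$ converge to positive limits.
\item Fix a small $\eps_*>0$. For imaginary $g\ne0$ small enough and $\lambda=r_-g^2$, there is a good trajectory $x_0,\dots,x_j$ with $\eps_*<\eps_j\le2\eps_*$. Moreover $\beta\kappa j\sim|g|^{-2}$ as $g\to0$.
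\end{enumerate}
\end{proposition}

\begin{proof}
In the first case, let $I\subset(0,\infty)$ be a compact interval whose interior contains $r_+$ and $[\varrho^{-1},\varrho]$. In the second case, let $I\subset(-\infty,0)$ be a compact interval whose interior contains $r_-$. Take $\bar y^2=4\max_I|r|^{-1}$, and note that $r_j=\lambda_j/\alpha_j$ satisfies $r_j^{-1}=y_j^2+O(\eps_j)$. As long as $x_j$ is $j$-good and $r_j\in I$, \eqref{e:beta} gives
\begin{equation}\label{e:rflow}
\alpha_{j+1}^{-1}=\alpha_j^{-1}+\beta\kappa+O(\eps_j)\;,\qquad r_{j+1}=r_j-\kappa\alpha_j\Pi(r_j)+O(\eps_j^5)\;.
\end{equation}
Near either end of $I$, the drift of $r_j$ has size comparable to $\eps_j^4$ and points inwards. Hence $r_{j+1}\in I$ and $|y_{j+1}|\le\bar y$. In the first case $\alpha_j$ decreases, so that $\eps_j$ remains small.

We now construct nested compact intervals $I_j$ of values of $\nu_0$. On $I_j$ the trajectory is good up to step $j$, and the continuous function $e_j^\nu/\eps_j^5$ maps $I_j$ onto $[-1,1]$. The interval $I_0$ exists because the stable components of $H_0$ vanish. Given $I_j$, \eqref{e:err} shows that the bound on $e^s$ propagates, and that $e_{j+1}^\nu/\eps_{j+1}^5$ takes values both above $1$ and below $-1$. The intermediate value theorem provides $I_{j+1}$.

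In the first case, choose $\nu_0\in\bigcap_jI_j$. By \eqref{e:rflow}, $\eps_j^{-4}$ is comparable to $g^{-2}+j$. Consequently $\sum_{i<j}\eps_i\lesssim\eps_j^{-3}$, which gives the formula for $\alpha_j$. It also follows that $\sum_j\alpha_j=\infty$ and $\sum_j\eps_j^5<\infty$. Since $\Pi(r)/(r-r_+)$ is positive on $I$, \eqref{e:rflow} implies $r_j\to r_+$. Finally, $\kappa\alpha_j=\beta^{-1}\log(\alpha_j/\alpha_{j+1})+O(\eps_j^5)$, and summing the last two lines of \eqref{e:beta} gives the claim about $Z_j$.

In the second case, $|\alpha_j|^{-1}$ decreases by at least $\beta\kappa/2$ at each step. We stop at the first $j$ for which some $\nu_0\in I_j$ has $\eps_j>\eps_*$, and we choose this $\nu_0$. The errors in the first equation of \eqref{e:rflow} add up to $O(\eps_0^{-3})=o(|g|^{-2})$, which gives the asymptotics of $j$.
\end{proof}

\section{Correlation Functions}

\subsection{Transporting the Sources}

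Fix a good trajectory and a number of steps $j$, and measure all momenta in the units of step $j$. For either species let $G$ be the free covariance, that is $|p|^{-2}$ or $S(p)$, and let $u_i(p)=u_{f_i}(L^{i-j}p/R)$. Write $\cG_i(J)$ for the normalised generating function of the physical fields of $x_i$, viewed as a formal series in a source $J$ of the appropriate parity. Also set
\[
\cA_i(h)=\E_{x_i}[\cZ_{x_i}(\,\cdot+h)]\big/\E_{x_i}[\cZ_{x_i}]\;,
\]
where $h$ shifts the physical fields. If the bosonic source has mean zero, the Gaussian translation formula gives
\begin{equation}\label{e:shift}
\cG_i(J)=e^{\frac12(J,u_iGJ)}\cA_i(u_iGJ)\;.
\end{equation}
Here signs are fixed by letting $e^{\frac12(J,GJ)}$ denote the free generating function and $GJ$ the contraction of the field with the source term.

\begin{lemma}\label{l:sources}
For all sources,
\[
\cG_0(Z_j^{1/2}J)=e^{\frac12(J,sGJ)}\,\cG_j(t_jJ/u_j)\;,
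\]
where $s$ and $t_j$ are scalar multipliers independent of the volume. The multipliers $sG$ and $t_j/u_j$ are polynomially bounded, uniformly in $j$. On compact sets of momenta, $t_j$ is bounded in $C^5$, and both $t_j$ and $s+t_j^2/u_j$ equal $1+O(\eps_j+L^{-2j})$.
\end{lemma}

\begin{proof}
Let $u_i'$ be the cut-off function just after the fluctuation integral of step $i$. That integral does not change $\cA_i$. Using \eqref{e:shift} before and after it, and then rescaling the fields, we find
\[
\cG_i(J)=\exp\Big(\tfrac12\big(J,(u_i-u_i^2/u_i')GJ\big)\Big)\,\cG_{i+1}\Big(\frac{u_iJ}{u_i'\sqrt{1+z_i}}\Big)\;.
\]
This identity also holds on the bosonic zero mode, with the multipliers extended by continuity. Indeed, on that mode it says that a Gaussian convolution of variance $\Gamma$ multiplies a Laplace transform by $e^{\Gamma J^2/2}$.

Put $d_i=1/u_i-1$. By \eqref{e:fplus}, $1/u_i'-1=(1+z_i)d_{i+1}$. Iterating gives the stated formula, with
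\[
t_i=u_0\prod_{l<i}\big(1+z_l(1-u_{l+1})\big)\;,\qquad s=\sum_{i<j}\frac{Z_j}{Z_i}\,t_i^2\big(d_i-(1+z_i)d_{i+1}\big)\;.
\]
We have
\[
|1-u_i|\lesssim1\wedge L^{2(i-j)}|p|^2\;,\quad|d_i|\lesssim L^{2(i-j)}|p|^2(1+|p|)^{14}\;,\quad|z_i|+|Z_j/Z_i-1|\lesssim4^{j-i}\eps_j\;.
\]
These bounds give the polynomial growth. On compact sets $1-u_i=O(L^{2(i-j)})$ also in $C^5$, which gives the claims about $t_i$ for all $i\le j$. Up to an error $O(\eps_j+L^{-2j})$, the sum defining $s$ then telescopes to $d_0-d_j$. Since $d_0=O(L^{-2j})$, the last claim follows.
\end{proof}

\subsection{Bounds Uniform in the Volume}

To extract a moment we take $J=\sum_i\varsigma_iJ_i$. The parameters $\varsigma_i$ have square zero, and are even or odd according to the field they are paired with. They generate a finite-dimensional superalgebra, which we equip with the $\ell^1$ norm. All our seminorms and estimates extend to even functionals with coefficients in this algebra.

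\begin{proposition}\label{p:volume}
Consider an infinite good trajectory and a torus $\T_{l+1}$ with $l\ge1$. Let $h=\sum_i\varsigma_ih_i$ be a shift on $\T_l$ such that $\|h\|_*=\sup_b(1+\dist(0,b))^5\|h\|_b$ is small enough. Then, uniformly in $j$ and $l$,
\[
\E_{x_j}\big[\cZ_{x_j}(\bPhi+\sigma h)\big]\big/\E_{x_j}\big[\cZ_{x_j}\big]=1+O(\|h\|_*)\;.
\]
\end{proposition}

\begin{proof}
For an activity $K'$ on a single torus, with no symmetry assumed, set
\[
\|K'\|_*=\sup_{X\text{ connected}}\big(1+\dist(0,X)\big)^5A^{(|X|-16)_+}\|K'(X)\|_{X,1}\;.
\]
In the first step, the shift amounts to replacing $\bxi$ by $\bxi+h/\delta$ in \eqref{e:F}. By \eqref{e:Fbound} and the proof of Lemma~\ref{l:gauss}, this replaces $K_{j+1}$ by $K_{j+1}+K'$ with $\|K'\|_*\lesssim\|h\|_*$, and changes nothing else.

In the later steps we extract only constants from $K'$. That is, we use $K+K'$ in the objects of the first type, we add $K'(X)_{0,0}(0)$ to $P(X)$, and we add
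\[
a_b=\sum_{X\supset b\text{ small}}|X|^{-1}K'(X)_{0,0}(0)
\]
to $W_\cQ(b)$. The algebra of Section~\ref{s:step} is unchanged, as are $V'$, $z$, $\theta$ and $\Gamma$. The outcome is an activity $K_+ +K'_+$ and an additional factor $\exp\sum_ba_b$. Since $5>4$, we have $\sum_b\|a_b\|\le C\|K'\|_*$.

Steps 1 and 2 of the proof of Theorem~\ref{t:step} did not use the symmetries, and they apply to this extended map. Hence
\[
\|K_+'-\cL'K'\|\lesssim(\eps+\|K'\|)\|K'\|\;,
\]
where $\cL'$ is given by \eqref{e:lin} without the middle sum and with $P(X)=K'(X)_{0,0}(0)$. This bound also holds in $\|\cdot\|_*$. To see this, note that $K_+'(U)$ depends only on those $K'(X)$ for which $X\subset LU$, or $X$ is small and meets $LU$. They satisfy $1+\dist(0,X)\ge c(1+\dist(0,U))$, and we may set all the others to zero before applying the bound.

If $\overline X=U$, then $\dist(0,X)\ge L\dist(0,U)$. The large sets therefore contribute at most $\frac18$ to the norm of $\cL'$ for $\|\cdot\|_*$, as before. Each small set gains a factor $C/L$ by Lemma~\ref{l:irr}. Furthermore,
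\[
\sum_{X\text{ small},\ \overline X=U}\big(1+\dist(0,X)\big)^{-5}\le C\big(1+\dist(0,U)\big)^{-5}\;.
\]
If $0\in U$, this holds because the sum over all small $X$ is bounded. Otherwise $\dist(0,U)\ge1$, and the sum is at most $CL^4(L\dist(0,U))^{-5}$.

Altogether, $\|K_+'\|_*\le\frac12\|K'\|_*$. The additional factors thus multiply to $1+O(\|h\|_*)$. When the torus $\T_1$ is reached, \eqref{e:last} shows that the remaining ratio is $1+O(\|K'\|)$.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take the trajectory from the first part of Proposition~\ref{p:flow}, and put $\mu_c=\eps_0^2\nu_0/R^2$. For $\Lambda=RL^{j+2}$, a change of units turns the model into the theory $x_0$ on the torus of side $ML^{j+2}$. Iterating the step down to $\T_1$ and using \eqref{e:last} shows that its normalisation is non-zero. After $j$ steps the torus has side $ML^2$. We set
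\[
g_\Lambda=\eps_j^2y_j\;,\qquad\lambda_\Lambda=\eps_j^4\;,\qquad Z_B=Z_{B,j}\;,\qquad Z_F=Z_{F,j}\;.
\]
Since $y_j$ moves in small steps and stays away from zero, $g_\Lambda>0$, and $\eta$ is comparable to $\eps_j+L^{-2j}$. Statements 1 and 2 follow from Proposition~\ref{p:flow}.

For sources without a bosonic zero mode, Lemma~\ref{l:sources} and \eqref{e:shift} give
\begin{equation}\label{e:final}
\cG_0(Z_j^{1/2}J)=\exp\Big(\tfrac12\big(J,(s+t_j^2/u_j)GJ\big)\Big)\,\cA_j(t_jGJ)\;.
\end{equation}
For the test functions of statement 3, the first factor is the free generating function up to $O(\eta)$. The functions $t_jGJ_i$ have Fourier transforms with fixed compact support which are bounded in $C^5$. They therefore decay like $|x|^{-5}$ together with their derivatives, and their (anti)periodisations have bounded $\|\cdot\|_*$ norm. In terms of $\bPhi$, a bosonic shift carries a factor $\eps_j$ and a fermionic shift a factor $\eps_j^{1/2}$. By Proposition~\ref{p:volume}, the coefficient in $\cA_j$ of a monomial with $a$ bosonic and $c$ fermionic sources is thus $O(\eps_j^{a+c/2})$. It vanishes for odd $c$, so $\cA_j=1+O(\eps_j)$. This proves statement 3.

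For statement 4 the torus is $\T_2$, and the sources are plane waves with non-exceptional momenta. The first factor in \eqref{e:final} then equals $1$. Let $V$ be the potential of $x_j$ with $\nu_j$ set to zero. Since $\nu_j$ and $\|K_j\|$ are $O(\eps_j)$, \eqref{e:last} shows that a bounded shift $h$ of $\bPhi$ satisfies
\[
\frac{\E_{x_j}[\cZ_{x_j}(\bPhi+h)]}{\E_{x_j}[\cZ_{x_j}]}=\frac{\int e^{-V(\T_2)(\Phi_0+h)}\,d\Phi_0}{\int e^{-V(\T_2)(\Phi_0)}\,d\Phi_0}+O(\eps_j)\;.
\]
By momentum conservation, $V(\T_2)(\Phi_0+h)-V(\T_2)(\Phi_0)$ is a multiple of the product of all the $\varsigma_i$. Its coefficient is the Yukawa or the quartic vertex, and does not depend on $\Phi_0$. Restoring the factor $\eps_j^2$ or $\eps_j^4$ and using $t_j=1+O(\eta)$ gives the two formulae.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:AF}]
Fix a small $\eps_*$ and let $g\to0$ along the imaginary axis. Take the trajectories from the second part of Proposition~\ref{p:flow}, and define $\Lambda=RL^{j+2}$, $m^2$, $Z_B$ and $Z_F$ as above. This gives the stated asymptotics of $g^2$.

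Since $\eps_j>\eps_*$, \eqref{e:last} and the estimates preceding it bound every moment of Fourier modes of the physical fields of $x_j$ on $\T_2$, uniformly in $\Lambda$ and polynomially in the momenta. By Lemma~\ref{l:sources}, the same is true for $\phi_R,\psi_R,\bar\psi_R$. A diagonal argument gives a subsequence along which all these moments converge. The correlation functions then converge as distributions.

The proof of statement 4 of Theorem~\ref{t:main} used the trajectory only up to step $j$, so it applies here. Fix one non-exceptional family of momenta for each of its two formulae. If $\eps_*$ is small, both moments stay away from zero. By translation invariance, the four-point moment at non-exceptional momenta equals the corresponding cumulant.

Finally, let $k=1$. Complex conjugation turns the one-flavour determinant $\det(1+g\chi(\cdot/\Lambda)S\phi)$ into the one with coupling $-g$, and conjugation by $\gamma_5$ turns it back. This determinant is therefore real, and its $n$-th power is non-negative for even $n$. The polynomial bounds give tightness in a Sobolev space of negative order, as well as uniform integrability of all moments. Along a further subsequence, the laws thus converge to a probability measure with the limiting moments, and its fourth cumulant is non-zero.
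\end{proof}

\appendix

\section{Proof of Lemma~\ref{l:cov}}\label{a:cov}

Let $\vartheta$ be a radial Schwartz probability density whose Fourier transform is supported in $\{|x|<1\}$, and put $\vartheta_R=R^4\vartheta(R\,\cdot)$. Define
\[
E_f(q)=\frac{\chi(q/L)-\chi(q)}{|q|^2}+L^{-2}f(q/L)\;,\quad f'=E_f-\vartheta_R*E_f\;,\quad\Gamma_f(p)=R^{-2}(\vartheta_R*E_f)(p/R)\;.
\]
Since $u_f(q/L)=\chi(q)+|q|^2E_f(q)$, the identity \eqref{e:split} holds. As $\Gamma_f$ is a convolution with $\vartheta$, its kernel has the stated support.

We have $E_0\ge c(1+|q|^2)^{-9}$, and for $d\le17$
\[
\big|\nabla^d\big(L^{-2}f(q/L)\big)\big|\le L^{16-d}\|f\|(1+|q|^2)^{-9}\;.
\]
Taking $\delta_L=cL^{-16}$, we get $E_f\ge0$, and hence $\Gamma_f\ge0$, whenever $\|f\|\le\delta_L$.

Convolution with $\vartheta_R$ is bounded for our weighted supremum norm, uniformly in $R\ge1$. By the mean value theorem, subtracting it from the identity gains a factor $C/R$ at the cost of one derivative. We use the second fact for $d\le16$ and the first for $d=17$. The linear part of $f\mapsto f'$ then has norm at most $C(L^{16}/R+1/L)$. All derivatives of $E_0$ decay at least like $(1+|q|^2)^{-9}$, so the image of $0$ has norm at most $C_L/R$. It remains to take first $L$ and then $R$ large.\qed

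\section{One-Loop Graphs}\label{a:loops}

Let $v$ be as in \eqref{e:v}, let $\ell=j\kappa$, and write $\int$ for $(2\pi)^{-4}\int d^4q$. The symbol $\doteq$ denotes equality up to an error bounded uniformly in $j$, for a fixed external momentum $p$. The propagators have range less than $1$, so the graphs below are the same on $\T_1$ as on $\R^4$.

The function $v/|q|^2$ is bounded on bounded sets, uniformly in $j$. For $|q|\ge1$, the difference between $v$ and the indicator function of $\{|q|\le L^j\}$ has bounded integral against $|q|^{-4}$ in absolute value. So does $|q|^d|\nabla^dv|$ for $1\le d\le3$. Hence $\int v^a|q|^{-4}\doteq\ell$ for $a\ge1$. Moreover, when an integrand is expanded in $p$ at large $q$, the terms with derivatives of $v$ give bounded contributions or vanish by parity. Expanding and averaging over angles, we find
\begin{gather*}
\int\Big(v(q)v(q+p)\frac{q\cdot(q+p)}{|q|^2|q+p|^2}-\frac{v(q)^2}{|q|^2}\Big)\doteq\int\frac{v^2}{|q|^4}\Big(\frac{2(q\cdot p)^2}{|q|^2}-|p|^2\Big)\doteq-\frac{|p|^2}2\,\ell\;,\\
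\int v(q)v(q+p)\frac{q+p}{|q|^2|q+p|^2}\doteq\int\frac{v^2}{|q|^4}\Big(p-\frac{2(q\cdot p)q}{|q|^2}\Big)\doteq\frac p2\,\ell\;.
\end{gather*}

Write $Y_a$ for the values of $Y$ on the standard basis of $\R^k$. Then
\[
Y(\phi)\gamma_\mu=\gamma_\mu Y(\phi)^*\;,\qquad Y(\phi)Y(\phi)^*=|\phi|^2\;,\qquad\sum_aY_aY(\phi)^*Y_a=(2-k)Y(\phi)\;.
\]
With $S_v=vS$, integrating out the fermionic fluctuation gives the effective potential
\[
-\operatorname{Tr}\log(1+gS_vY)+\bar\psi\big(gY-g^2YS_vY+g^3YS_vYS_vY-\cdots\big)\psi\;.
\]
The irreducible one-loop graphs are therefore the following, where $\doteq$ refers to the coefficients of the couplings.
\begin{enumerate}
\item The fermion bubble $\frac{g^2}2\operatorname{Tr}(S_vY)^2$ contributes $-Ng^2$ times the first integral above to $\Sigma_B(p)-\Sigma_B(0)$. This is $\doteq\frac N2g^2|p|^2\ell$.
\item The fermion self-energy is $-g^2\sum_a\int Y_aS_v(q+p)Y_a\,v(q)|q|^{-2}\doteq\frac k2g^2\,i\slashed p\,\ell$.
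\item The vertex graph is $g^3\sum_a\int Y_aS_vY(\phi)S_vY_a\,v|q|^{-2}\doteq-(2-k)g^3\ell\,Y(\phi)$.
\item The fermion box is $\frac{g^4}4\int\operatorname{tr}(S_vY(\phi))^4\doteq\frac14Ng^4\ell\,|\phi|^4$.
\item The Hessian of $\frac\lambda4|\phi|^4$ has the eigenvalue $3\lambda|\phi|^2$ once and $\lambda|\phi|^2$ with multiplicity $k-1$. The boson bubble is thus $\doteq-\frac14(k+8)\lambda^2\ell\,|\phi|^4$.
\end{enumerate}
The boson tadpole does not depend on $p$, and fermion loops with an odd number of vertices vanish by chiral symmetry.

\section{Glossary}

\begin{center}
\begin{tabular}{lll}
\toprule
Object & Meaning & Reference\\
\midrule
$|\cdot|_{X,\Phi,t}$, $w_t$, $\|\cdot\|_{X,t}$ & Seminorm, large field weight, weighted norm & Section~\ref{s:norms}\\
$\cV$, $\cQ$ & Local potentials; constant and kinetic terms & Section~\ref{s:norms}\\
$\Loc$ & Projection onto $\cV\oplus\cQ$ & Lemma~\ref{l:loc}\\
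$x$, $\cZ_x$, $\E_x$ & Effective theory, its weight and its free integral & Section~\ref{s:states}\\
$u_f$, $\Gamma_f$ & Cut-off function, fluctuation covariance & Lemma~\ref{l:cov}\\
$z_B$, $z_F$ & Wave function renormalisations of one step & Section~\ref{s:step}\\
$H_j$ & Approximate critical surface & Lemma~\ref{l:manifold}\\
$\alpha_j$, $\lambda_j$ & Running values of $g^2$ and $\lambda$ & Proposition~\ref{p:beta}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
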